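\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Exa}[Theorem]{Example}
\numberwithin{equation}{section}

\def\Prob{\mathbb{P}}
\def\Erw{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\cS{\mathcal{S}}
\def\cP{\mathcal{P}}
\def\cH{\mathcal{H}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\eps{\varepsilon}
\def\1{\mathbf{1}}
\allowdisplaybreaks

\begin{document}

\title{Local ratio theorems for recurrent random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_n$ be the probability that a recurrent aperiodic random walk on $\Z^d$ first returns to the origin at time $n$. In 1963, Kesten showed for symmetric walks, and for certain walks attracted to a stable law, that the transition probabilities of the walk killed on a finite set converge when divided by $f_n$. The general case was left open. We prove this convergence for every recurrent aperiodic walk, with no condition on symmetry, moments or tails. The main step is to show that the return time is always locally subexponential, that is, $f_{n+1}\sim f_n$ and $(f*f)_n\sim 2f_n$. This step is carried out for Markov random walks with a geometrically recurrent driving chain, and so covers all recurrent aperiodic walks on infinite finitely generated groups. The proof cuts the path at its return times and compares the resulting excursions. It rests on an inequality between first return probabilities which holds for all lattice walks and is an equality for simple random walk.
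\end{abstract}

\noindent\textbf{AMS 2020 subject classifications:} 60G50 (60J10, 60K05, 60K15)

\smallskip
\noindent\textbf{Keywords:} recurrent random walk, Markov random walk, ratio limit theorem, first return time, excursion, local subexponentiality, potential kernel, duality

\section{Introduction}

Ratio limit theory compares probabilities attached to a random walk in situations where none of them has a tractable asymptotic form. Let $(S_n)_{n\ge0}$ be an irreducible, aperiodic and recurrent random walk on $\Z^d$ with iid increments, $T:=\inf\{n\ge1:S_n=0\}$, and $a$ the potential kernel. There are three basic assertions, in increasing order of difficulty:
\begin{description}\itemsep2pt
\item[(1)] $\Prob_x(S_n=y)/\Prob_0(S_n=0)\to1$ for all $x,y$;
\item[(2)] $\Prob_x(T>n)/\Prob_0(T>n)\to a(x)$ for all $x\ne0$;
\item[(3)] $\Prob_x(T=n)/\Prob_0(T=n)\to a(x)$ for all $x\neq0$, and, more generally, the transition probabilities of the walk killed on a finite set converge when divided by $f_n:=\Prob_0(T=n)$.
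\end{description}
The first two hold for every such walk. Assertion (1) goes back to Chung and Erd\H{o}s \cite{CE}, see \cite[Sect.~5]{Spitzer}, and (2) is due to Kesten and Spitzer \cite{KS}, see \cite[Sect.~32]{Spitzer}. Assertion (3) is the subject of Kesten's sequel \cite{Kesten}. He obtained it under additional hypotheses, which cover symmetric walks and certain walks attracted to a symmetric stable law, and left open whether it is always true.

Our purpose is to prove (3) for all walks. The obstacle is that $f_n$ can be extremely irregular (Subsection \ref{subsec:irregular}), so that (3) cannot be read off from (2). In particular, one must exclude that two long excursions of total length $n$ are about as likely as a single excursion of length $n$. Recurrence and group invariance alone do not exclude this (Example \ref{exa:torsion}). We will use the order of $\Z^d$ to show that
\begin{equation}\label{eq:intro}
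n(n-1)f_n\ \ge\ \sum_{j+k+l=n}(j-1)f_j\,(k-1)f_k\,\Prob_0(S_l=0).
\end{equation}
Hence, up to a constant factor, a closed path of length $n$ is no more likely to begin and end with excursions of length of order $n$ than to be one excursion. Now take two excursions and insert the shorter into the middle of the longer. This produces a closed path of the kind just described in order $n$ ways, and recurrence leaves comparatively few ways to undo the operation.

The extension to Markov random walks draws on the fluctuation theory of Alsmeyer and Buckmann \cite{AB}. They cut a Markov random walk (MRW) at the returns of its driving chain to a fixed state, work with the embedded ordinary random walk, and control the excursions separately, with the help of duality and of solidarity between states. We cut twice, first at the returns of the driving chain and then at the returns of the embedded walk to the origin. As a result, our theorem on $f_n$ holds for MRW as well. The flower-shaped chains of \cite{AB} also provide one of our counterexamples. The other borrowed device is to compare paths of different lengths by inserting and deleting a fixed pattern, as in Kesten's work on self-avoiding walks \cite{KestenSAW}. Inequality \eqref{eq:intro} and its use appear to be new.

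Work after \cite{Kesten} has concentrated on walks for which $f_n$ has an explicit asymptotic form. Jain and Pruitt \cite{JP} found this form for planar walks with finite variance, and Alexander and Berger \cite{AlexBer} studied renewal sequences with slowly varying tails. Uchiyama obtained estimates for the killed walk which are uniform in space, for finite variance in \cite{U1,U2} and for stable domains of attraction with index in $(1,2)$ in \cite{U3}. For transient asymptotically stable walks see Doney and Korshunov \cite{DK}. Locally subexponential sequences were studied by Chover, Ney and Wainger \cite{CNW}. We know of no earlier proof of (3), or of $(f*f)_n\sim2f_n$, for arbitrary recurrent walks.

Plan of the article: Section \ref{sec:examples} gives examples, and Section \ref{sec:ORW} states the two known theorems on which our proofs rely. Notation is fixed in Section \ref{sec:prelim}. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proofs}, after two solidarity lemmata in Section \ref{sec:solidarity}. Section \ref{sec:counter} contains counterexamples. Two routine lemmata are deferred to an Appendix, which is followed by a Glossary.

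\section{Examples}\label{sec:examples}

\subsection{Walks with irregular return probabilities}\label{subsec:irregular}

Given integers $1=L_0<L_1<\ldots$, let the generic increment $X$ satisfy $\Prob(X=-1)=1/3$ and $\Prob(X=L_j)=4^{-j}/L_j$ for $j\ge1$, with the remaining mass at $0$. The walk is centered and thus recurrent. A closed path of length $n<L_j$ has no step of size $L_j$ or more, and $\Erw X\1_{\{X<L_j\}}\le-4^{-j}$. Hoeffding's inequality gives
$$ f_n\ \le\ \exp\left(-\frac{2n}{16^{j}(1+L_{j-1})^2}\right),\quad n<L_j. $$
For any prescribed $\eps_n\downarrow0$, we can therefore choose the $L_j$ so that $f_n\le e^{-\eps_nn}$ infinitely often. Yet $f_n\ge n^{-3}$ infinitely often, because $\sum_n nf_n=\infty$. Our results apply to these walks.

\subsection{Random walks on groups}\label{subsec:groups}

If an infinite finitely generated group carries an irreducible recurrent random walk $(Z_n)_{n\ge0}$, then it has a subgroup $\Lambda$ of finite index isomorphic to $\Z$ or $\Z^2$. This is a theorem of Varopoulos, see \cite[Thm.~3.24]{Woess}. Choose representatives $g_i$ of the right cosets of $\Lambda$ and write $Z_n=S_ng_{M_n}$ with $S_n\in\Lambda$. Then $(M_n,S_n)_{n\ge0}$ is a MRW with finite driving chain. So Theorem \ref{thm:MRW} applies to every irreducible, aperiodic and recurrent random walk on an infinite finitely generated group.

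\section{Ordinary random walks}\label{sec:ORW}

By an \emph{ordinary} random walk we mean a walk on $\Z^d$, $d\ge1$, with iid increments distributed as $X$. We assume it to be irreducible, aperiodic and recurrent as a Markov chain, hence strongly aperiodic in the terminology of \cite{Spitzer}. It is called \emph{exceptional} if $d=1$ and $\sigma^2:=\Erw X^2<\infty$. The potential kernel
$$ a(x)\ :=\ \sum_{n\ge0}\big(\Prob_0(S_n=0)-\Prob_x(S_n=0)\big) $$
exists for every such walk \cite[Sects.~12 and 28]{Spitzer}. Put $a^*(x):=a(x)+\1_{\{x=0\}}$. The following is Spitzer's uniqueness theorem \cite[Sect.~31]{Spitzer}.

\begin{Theorem}\label{thm:Spitzer}
If the walk is not exceptional, then $a$ is the only function $\varphi\ge0$ with $\varphi(0)=0$ and $\Erw\varphi(x+X)=\varphi(x)+\1_{\{x=0\}}$ for all $x\in\Z^d$.
\end{Theorem}

For finite nonempty $B\subset\Z^d$, $x,y\in\Z^d$ and $n\ge1$, define $T_B:=\inf\{n\ge1:S_n\in B\}$ and
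\begin{equation}\label{eq:def q}
q_n^B(x,y)\ :=\ \Prob_x(S_n=y,\,T_B\ge n),\qquad q_n\ :=\ q_n^{\{0\}}.
\end{equation}
Thus $q_n(0,0)=f_n$ and $q_n(x,0)=\Prob_x(T=n)$. The exceptional case is known, see Kesten \cite{Kesten} and, for uniform versions, Uchiyama \cite{U1,U2}.

\begin{Theorem}\label{thm:finite variance}
If the walk is exceptional, then $q_n(x,y)/f_n\to a^*(x)a^*(-y)+\sigma^{-4}xy$ for all $x,y\in\Z$.
\end{Theorem}

\section{Preliminaries}\label{sec:prelim}

Let $\cS$ be countable and $d\ge1$. A MRW is here a Markov chain $(M_n,S_n)_{n\ge0}$ on $\cS\times\Z^d$ whose transition probabilities are invariant under translations of the second coordinate. Fix $i\in\cS$ and start the chain at $(i,0)$. Let $0=\tau_0<\tau_1<\ldots$ be the times at which the driving chain $(M_n)_{n\ge0}$ visits $i$. Our standing assumptions are:
\begin{description}\itemsep2pt
\item[(A1)] $(M_n,S_n)_{n\ge0}$ is irreducible, aperiodic and recurrent.
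\item[(A2)] $\Erw e^{\theta\tau_1}<\infty$ for some $\theta>0$.
\end{description}
Nothing else is assumed about the increments. Condition (A2) is automatic if $\cS$ is finite, and ordinary walks correspond to $\cS=\{i\}$. Put $\mu:=\Erw\tau_1$, let $T$ be the first return time to $(i,0)$, and
$$ f_n:=\Prob(T=n),\qquad r_m:=\Prob(T\ge m),\qquad u_n:=\Prob(M_n=i,\,S_n=0). $$
The embedded walk $(S_{\tau_k})_{k\ge0}$ has iid increments and is irreducible and null recurrent on $\Z^d$. Hence $\Erw T=\infty$ and $0<r_m\to0$.

The pairs $\xi_k:=(S_{\tau_k}-S_{\tau_{k-1}},\tau_k-\tau_{k-1})$, $k\ge1$, are iid. A value taken by $\xi_1$ with positive probability is called a \emph{letter}. For a \emph{word} $w=((s_1,t_1),\ldots,(s_k,t_k))$, $k\ge0$, we define its length, positions, duration and weight by
$$ |w|:=k,\quad w(j):=s_1+\ldots+s_j,\quad t(w):=t_1+\ldots+t_k,\quad p(w):=\prod_{j=1}^k\Prob(\xi_1=(s_j,t_j)). $$
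Its \emph{displacement} is $w(|w|)$. The weight of a set of words is the sum of the weights of its elements. At most one initial segment of $(\xi_k)_{k\ge1}$ has duration $n$. Therefore, if $\cN$ is a set of words of duration $n$, then
\begin{equation}\label{eq:weight}
p(\cN)\ =\ \Prob\big(\text{some initial segment of }(\xi_k)_{k\ge1}\text{ lies in }\cN\big)\ \le\ 1.
\end{equation}
We say that a word $\gamma$ \emph{occurs in $w$ at $j$} if it is formed by the letters $j+1,\ldots,j+|\gamma|$ of $w$. The number of such $j$ is denoted $O_\gamma(w)$.

A \emph{loop} is a word with displacement $0$. An \emph{excursion} is a nonempty loop $e$ with $e(j)\ne0$ for $0<j<|e|$. Every loop is a concatenation of excursions in a unique way. The loops of duration $n$ have total weight $u_n$, and the excursions of duration $n$ have total weight $f_n$. More generally, let $\cP_n^B(x,y)$ be the set of words $w$ of duration $n$ and displacement $y-x$ such that $x+w(j)\notin B$ for $0<j<|w|$. Its weight is denoted $q_n^B(x,y)$, which agrees with \eqref{eq:def q} for ordinary walks. We omit $B$ if $B=\{0\}$.

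\section{Main results}\label{sec:main}

Our first theorem says that the return time is locally subexponential.

\begin{Theorem}\label{thm:MRW}
For a MRW satisfying (A1) and (A2), $f_n>0$ for all large $n$, and the following assertions hold:
\begin{description}\itemsep3pt
\item[(a)] $\lim_{n\to\infty}f_{n+1}/f_n=1$.
\item[(b)] $\displaystyle\limsup_{n\to\infty}\frac1{f_n}\sum_{k=m}^{n-m}f_kf_{n-k}\le3000\,\mu^3\,r_m$ for all $m\ge1$.
\item[(c)] $\lim_{n\to\infty}f^{*k}_n/f_n=k$ for all $k\ge1$, where $f^{*k}$ is the law of the $k$th return time.
\end{description}
\end{Theorem}

The second theorem answers Kesten's question. By translation invariance, we may suppose that $0\in B$. Put
$$ g_B(x)\ :=\ a^*(x)-\Erw_xa(S_{T_B}),\qquad\lambda_B(x)\ :=\ x-\Erw_xS_{T_B}. $$
Let ${}^{\#}g_B$ and ${}^{\#}\lambda_B$ be the same functions for the \emph{dual} walk, which has increment $-X$ and potential kernel $x\mapsto a(-x)$.

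\begin{Theorem}\label{thm:ratio}
Let $(S_n)_{n\ge0}$ be any irreducible, aperiodic and recurrent ordinary random walk on $\Z^d$, and let $B\ni0$ be finite. Then, for all $x,y\in\Z^d$,
$$ \lim_{n\to\infty}\frac{\Prob_x(S_n=y,\,T_B\ge n)}{f_n}\ =\
\begin{cases}
g_B(x)\,{}^{\#}g_B(y)+\sigma^{-4}\lambda_B(x)\,{}^{\#}\lambda_B(y)&\text{in the exceptional case},\\
g_B(x)\,{}^{\#}g_B(y)&\text{otherwise}.
\end{cases} $$
In particular, $\Prob_x(T=n)/\Prob_0(T=n)\to a(x)$ for all $x\ne0$.
\end{Theorem}

\begin{Rem}
The exceptional case is included for completeness and is deduced from Theorem \ref{thm:finite variance}. In all cases, the Markov property and Theorem \ref{thm:MRW}(a) now give
$$ \lim_{n\to\infty}\Prob_0(S_1=x_1,\ldots,S_k=x_k\,|\,T=n)\ =\ \Prob_0(S_1=x_1,\ldots,S_k=x_k)\,a(x_k) $$
for nonzero $x_1,\ldots,x_k$. So an excursion conditioned on its exact length always converges locally to the Doob transform of the killed walk by $a$.
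\end{Rem}

Both theorems depend on the following inequality. We use formal power series in $z$ and write $\succeq$ for coefficientwise comparison. With $e$ ranging over all excursions, define
$$ U:=\sum_{n\ge0}u_nz^n,\qquad\Gamma:=\sum_e(|e|-1)\,p(e)z^{t(e)},\qquad\Phi:=\sum_e|e|(|e|-1)\,p(e)z^{t(e)}. $$

\begin{Prop}\label{prop:inequality}
We have $\Phi\succeq U\,(2\Gamma+\Gamma^2)$.
\end{Prop}

For ordinary walks this contains \eqref{eq:intro}. The proof does not use (A2), aperiodicity or the recurrence of the embedded walk, and it gives equality for nearest-neighbour walks on $\Z$.

\section{Solidarity results}\label{sec:solidarity}

The two lemmata of this section allow us to change the end points and the duration of a path. In both, $x,y\in\Z^d$ and the finite set $B\ni0$ are fixed.

\begin{Lemma}\label{lem:domination}
There are $l\ge0$ and $C<\infty$ such that $q_n^B(x,y)\le q_n(x,y)\le Cf_{n+l}$ for all $n\ge1$.
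\end{Lemma}

\begin{proof}
Let $\alpha$ and $\beta$ be words of minimal length with displacements $x$ and $-y$, respectively. They exist by irreducibility, and by minimality neither of them repeats a position. So $w\mapsto\alpha w\beta$ maps $\cP_n(x,y)$ injectively into the excursions of duration $n+t(\alpha)+t(\beta)$.
\end{proof}

\begin{Lemma}\label{lem:insertion}
If $f_k>0$ and $\eps>0$, then there is $c>0$ such that
$$ \big|q_n^B(x,y)-q_{n-k}^B(x,y)\big|\ \le\ \eps\,\big(q_n^B(x,y)+q_{n-k}^B(x,y)\big)+O(e^{-cn}). $$
\end{Lemma}

\begin{proof}
Fix an excursion $\gamma$ of duration $k$ and put $K:=\{b-\gamma(l):b\in B,\ 0\le l\le|\gamma|\}$. For $v\in\cP_{n-k}^B(x,y)$, let $I(v)$ be the number of $0<j<|v|$ with $x+v(j)\notin K$. For $w\in\cP_n^B(x,y)$, let $O'(w)$ be the number of $0<j<|w|-|\gamma|$ at which $\gamma$ occurs. Inserting $\gamma$ after the $j$th letter is a bijection between the pairs $(v,j)$ and the pairs $(w,j)$ so counted. It multiplies the weight by $p(\gamma)$. Hence
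$$ \sum_{v\in\cP_{n-k}^B(x,y)}p(v)\,\frac{\mu I(v)}{n}\ =\ \sum_{w\in\cP_n^B(x,y)}p(w)\,\frac{\mu O'(w)}{p(\gamma)n}. $$
Both fractions are bounded, and $|O'(w)-O_\gamma(w)|\le2$. By parts (a), (b) and (d) of Lemma \ref{lem:LD}, both fractions are within $\eps$ of $1$ outside sets of weight $O(e^{-cn})$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop:inequality}}

The generating function of a set of words is the sum of $p(w)z^{t(w)}$ over this set. Let $U_x$ be the generating function of the words with displacement $x$, so that $U_0=U$, and put $H_x:=U_x/U$. For $x\ne0$, the series $H_x$ has two interpretations. Cutting a word at its first visit to $x$ shows that $H_x$ generates the words which reach $x$ at their end for the first time. Cutting at the last visit to $0$ shows that it also generates the words with displacement $x$ which never come back to $0$. By \eqref{eq:weight}, each coefficient of $\sum_xH_x$ is at most $1$. Thus all series below have finite coefficients.

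The words with displacement $x+y$ which visit $x$ are generated by $H_xU_y$. Therefore
\begin{equation}\label{eq:supermult}
UH_{x+y}\ \succeq\ UH_xH_y\quad\text{for all }x,y\in\Z^d.
\end{equation}

Cutting an excursion $e$ at one index $0<j<|e|$ gives
\begin{equation}\label{eq:one mark}
\Gamma\ =\ \sum_{x\ne0}H_xH_{-x}.
\end{equation}
Next cut it at two indices $0<j\le j'<|e|$, which can be done in $|e|(|e|-1)/2$ ways. If $e(j)=x$ and $e(j')=y$, then the outer pieces are generated by $H_x$ and $H_{-y}$. The middle piece leads from $x$ to $y$ and avoids $0$, so it is generated by $U_{y-x}-H_{-x}U_y$. This difference vanishes if $x=0$ or $y=0$, and we may sum over all $x,y$. We obtain
\begin{equation}\label{eq:two marks}
\frac{\Phi}{2}\ =\ \sum_{x,y}H_x\,(U_{y-x}-H_{-x}U_y)\,H_{-y}\ =\ U\sum_{x_1+x_2+x_3=0}H_{x_1}H_{x_2}H_{x_3}\ -\ U(1+\Gamma)^2.
\end{equation}
The triple sum equals $1+3\Gamma+\Theta$, where $\Theta$ is the contribution of the triples without a zero entry.

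Order $\Z^d$ lexicographically. Among three nonzero elements with sum $0$, exactly two have the same sign. Hence
$$ \Theta\ =\ 3\,{\sum}'H_xH_yH_{-x-y}, $$
where $\sum'$ runs over the pairs $(x,y)$ which are both positive or both negative. The summand in \eqref{eq:one mark} is even in $x$, so each sign contributes $\Gamma/2$ there. Now \eqref{eq:supermult} yields
$$ U\Theta\ \succeq\ 3U\,{\sum}'H_xH_{-x}H_yH_{-y}\ =\ 6U\left(\frac\Gamma2\right)^2\ =\ \frac32\,U\Gamma^2. $$
Substituting this into \eqref{eq:two marks} gives $\Phi/2\succeq U(\Gamma+\Gamma^2/2)$.\qed

\subsection{Proof of Theorem \ref{thm:MRW}}

Since $|e|\le t(e)$, the coefficient of $z^n$ in $\Phi$ is at most $n^2f_n$. Fix an excursion $\gamma$ with at least two letters. Proposition \ref{prop:inequality} gives $n^2f_n\ge p(\gamma)u_{n-t(\gamma)}$. The sequence $(u_n)_{n\ge0}$ is supermultiplicative, ultimately positive, bounded and not summable. So $u_n^{1/n}\to1$ by Fekete's lemma. It follows that $f_n>0$ for all large $n$ and
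\begin{equation}\label{eq:subexp}
e^{-cn}\ =\ o(f_n)\quad\text{for every }c>0.
\end{equation}

\smallskip
(a) By \eqref{eq:subexp} and Lemma \ref{lem:insertion} with $x=y=0$ and $B=\{0\}$, we have $f_{n-k}/f_n\to1$ whenever $f_k>0$. The integers $k$ with $f_{n-k}/f_n\to1$ form a subgroup of $\Z$, which equals $\Z$ by aperiodicity.

\smallskip
(b) Fix $m$ and put $\ell:=\lfloor n/(9\mu)\rfloor$. Let $\cW_n$ be the set of loops of duration $n$ whose first and last excursions both have more than $\ell$ letters. Such a loop is either a single excursion, or it consists of two excursions of this size with an arbitrary loop between them. By Proposition \ref{prop:inequality},
\begin{equation}\label{eq:W_n}
p(\cW_n)\ \le\ f_n+\frac{[z^n]\,\Gamma U\Gamma}{\ell^2}\ \le\ \left(1+\frac{n^2}{\ell^2}\right)f_n,
\end{equation}
where $[z^n]$ extracts the coefficient of $z^n$.

Consider the pairs $(e,e')$ of excursions with
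$$ t(e)+t(e')=n,\qquad m\le t(e')\le n/2,\qquad|e|\ge3\ell. $$
The first two conditions imply $3\ell\le2t(e)/(3\mu)$. By Lemma \ref{lem:LD}(a), the third condition therefore removes only weight $O(e^{-cn})$, and the total weight of our pairs is
$$ \sum_{m\le k\le n/2}f_kf_{n-k}\ -\ O(e^{-cn}). $$
For such a pair and $\ell\le j<2\ell$, let $w$ be obtained by inserting $e'$ into $e$ after the $j$th letter. The inserted part may well visit $0$. However, the positions of $w$ with indices $1,\ldots,j$ and $j+|e'|,\ldots,|w|-1$ are interior positions of $e$ and thus nonzero. Since $j\ge\ell$ and $|e|-j>\ell$, we conclude that $w\in\cW_n$.

The map $(e,e',j)\mapsto(w,j)$ is injective, because $e'$ is the shortest nonempty loop occurring in $w$ at $j$. Let $N_m(w)$ be the number of $j$ at which an excursion of duration at least $m$ occurs in $w$. As $p(w)=p(e)p(e')$, Lemma \ref{lem:LD}(c) gives
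\begin{align*}
\ell\sum_{m\le k\le n/2}f_kf_{n-k}\ &\le\ \sum_{w\in\cW_n}p(w)N_m(w)+O(ne^{-cn})\\
&\le\ 2r_mn\,p(\cW_n)+O(ne^{-c'n})
\end{align*}
for some $c'>0$. Now use \eqref{eq:subexp}, \eqref{eq:W_n}, $n/\ell\to9\mu$ and the symmetry of $f_kf_{n-k}$ to obtain
$$ \limsup_{n\to\infty}\frac1{f_n}\sum_{k=m}^{n-m}f_kf_{n-k}\ \le\ 36\mu\,(1+81\mu^2)\,r_m\ \le\ 3000\,\mu^3r_m. $$

\smallskip
(c) Since $\sum_nf_n=1$, this follows from Lemma \ref{lem:convolution} by induction on $k$.\qed

\subsection{Proof of Theorem \ref{thm:ratio}}

The walk is now ordinary. Letters are thus steps, duration equals length, and $\mu=1$. Theorem \ref{thm:MRW}(a) and Lemma \ref{lem:domination} give the first relation in
\begin{equation}\label{eq:regular}
q_n^B(x,y)\ =\ O(f_n),\qquad q_{n-k}^B(x,y)-q_n^B(x,y)\ =\ o(f_n)\quad\text{for all }k\in\Z.
\end{equation}
The second one follows from Lemma \ref{lem:insertion} and \eqref{eq:subexp} if $f_k>0$. It extends to all $k$, since the $k$ for which it holds form a group.

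To identify the limit points of $q_n/f_n$, we must show that a long excursion does not begin with a large jump. Let $b_n^R(x,y)$ be the weight of the words in $\cP_n(x,y)$ whose first step has norm greater than $R$.

\begin{Lemma}\label{lem:tight}
For all $x,y\in\Z^d$, $\displaystyle\lim_{R\to\infty}\limsup_{n\to\infty}\frac{b_n^R(x,y)}{f_n}=0$.
\end{Lemma}

\begin{proof}
We postpone the large jump in many different ways. Let $\cH$ be a finite set of nonempty words $\eta$ such that $\eta(j)\ne0$ for $0<j\le|\eta|$. Its weight $p(\cH)$ can be made arbitrarily large, because $\sum_{j\ge1}\Prob_0(T>j)=\infty$. Put $d_\eta:=\eta(|\eta|)-x$. By irreducibility and aperiodicity, there are an integer $l$ and nonempty words $\kappa_\eta$, $\eta\in\cH$, with displacement $-d_\eta$ and length $l-|\eta|$. Define the finite set
$$ K\ :=\ \{-d_\eta-\kappa_\eta(j):\eta\in\cH,\ 0\le j\le|\kappa_\eta|\}\setminus\{0\}, $$
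and let $R$ exceed the norms of all steps of all words in $\cH$. Call a word $v$ counted by $b_n^R(x,y)$ \emph{good} if $x+v(j)\notin K$ for $1\le j\le n/2$. Let $b_n'$ be the weight of the good words and $b_n''$ that of the others.

We first estimate $b_n''$. Cutting at a visit to $K$ gives
$$ b_n''\ \le\ \sum_{x'\in K}\ \sum_{1\le k\le n/2}b_k^R(x,x')\,q_{n-k}(x',y). $$
Bound $b_k^R(x,x')$ by $\Prob(|X|>R)$ for $k<m$ and by $q_k(x,x')$ for $k\ge m$. For all large $m$, \eqref{eq:regular} and Theorem \ref{thm:MRW} then yield
$$ \limsup_{n\to\infty}\frac{b_n''}{f_n}\ \le\ C\,\big(m\,\Prob(|X|>R)+r_m\big), $$
where $C$ does not depend on $m$ or $R$. The left-hand side therefore tends to $0$ as $R\to\infty$.

Turning to $b_n'$, take a good word $v$, $\eta\in\cH$ and $1\le j\le n/2$. Write $v=v'v''$ with $|v'|=j$ and put
$$ w\ :=\ \eta\,v'\,\kappa_\eta\,v''. $$
The positions of $w$ along $\eta$ are nonzero. Along $v'$ they have the form $x+v(h)+d_\eta$ with $1\le h\le j$, and along $\kappa_\eta$ the form $x+v(j)+d_\eta+\kappa_\eta(h)$. These are nonzero, since $x+v(h)\notin K\cup\{0\}$ for $1\le h\le j$. Along $v''$ they are the original positions $x+v(h)$. Thus $w\in\cP_{n+l}(0,y)$.

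Let $\cP^\eta$ be the set of words in $\cP_{n+l}(0,y)$ which begin with $\eta$ followed by a step of norm greater than $R$. Then $w\in\cP^\eta$, and the sets $\cP^\eta$, $\eta\in\cH$, are disjoint by the choice of $R$. For fixed $\eta$, the pair $(w,j)$ determines $v$, and $\kappa_\eta$ occurs in $w$ at $|\eta|+j$. By Lemma \ref{lem:LD}(b),
$$ \lfloor n/2\rfloor\,p(\eta)p(\kappa_\eta)\,b_n'\ \le\ \sum_{w\in\cP^\eta}p(w)O_{\kappa_\eta}(w)\ \le\ 2n\,p(\kappa_\eta)\,p(\cP^\eta)+O(ne^{-cn}). $$
Divide by $\lfloor n/2\rfloor p(\kappa_\eta)$ and sum over $\eta$. For large $n$, this gives
$$ p(\cH)\,b_n'\ \le\ 5\,q_{n+l}(0,y)+O(e^{-cn}). $$
By \eqref{eq:subexp}, \eqref{eq:regular} and the estimate of $b_n''$, we arrive at
$$ \lim_{R\to\infty}\limsup_{n\to\infty}\frac{b_n^R(x,y)}{f_n}\ \le\ \frac5{p(\cH)}\,\limsup_{n\to\infty}\frac{q_n(0,y)}{f_n}. $$
The last limit superior is finite and does not depend on $\cH$. Letting $p(\cH)\to\infty$ completes the proof.
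\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
\textsc{Case 1}. $B=\{0\}$. Here $g_B(x)=a^*(x)$, ${}^{\#}g_B(y)=a^*(-y)$, and $\lambda_B$, ${}^{\#}\lambda_B$ are the identity. In view of Theorem \ref{thm:finite variance}, we may assume that the walk is not exceptional.

By \eqref{eq:regular} and a diagonal argument, every sequence of integers tending to infinity has a subsequence along which $q_n(x,y)/f_n\to L(x,y)<\infty$ for all $x,y$. The ratios $q_{n-1}(x,y)/f_n$ have the same limits. Lemma \ref{lem:tight} allows us to pass to the limit in
$$ q_n(x,y)\ =\ \sum_{x'\ne0}\Prob(X=x'-x)\,q_{n-1}(x',y). $$
For fixed $y$, the function $\varphi(x):=L(x,y)\1_{\{x\ne0\}}$ therefore satisfies
$$ \Erw\varphi(x+X)\ =\ \varphi(x)+L(0,y)\1_{\{x=0\}},\quad x\in\Z^d. $$
If $L(0,y)>0$, then $\varphi=L(0,y)\,a$ by Theorem \ref{thm:Spitzer}. If $L(0,y)=0$, then $\varphi$ is nonnegative, harmonic and zero at the origin, so it vanishes by irreducibility. In both cases $L(x,y)=a^*(x)L(0,y)$.

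Reversing the order of the steps gives the duality relation $q_n(x,y)=q_n(-y,-x)$. Since $L(0,0)=1$, we infer $L(0,y)=L(-y,0)=a^*(-y)$. So $L(x,y)=a^*(x)a^*(-y)$ for every subsequence, as required.

\smallskip
\textsc{Case 2}. General $B$. Let $L$ be the limit found in Case 1, and let $L_B$ be a pointwise limit of $q_n^B/f_n$ along a subsequence. View these as matrices indexed by $\Z^d$, together with
$$ G:=\sum_{n\ge1}q_n,\qquad G_B:=\sum_{n\ge1}q_n^B,\qquad D(x,y):=\1_{\{x=y\in B\setminus\{0\}\}}. $$
All entries are finite by \eqref{eq:regular}, and the matrix products below involve only finite sums. Cutting at the first or at the last interior visit to $B\setminus\{0\}$, we get
$$ q_n-q_n^B\ =\ \sum_{k=1}^{n-1}q_k^BD\,q_{n-k}\ =\ \sum_{k=1}^{n-1}q_kD\,q_{n-k}^B. $$
The first identity, \eqref{eq:regular} and Lemma \ref{lem:convolution} give $L-L_B=L_BDG+G_BDL$, that is,
$$ L_B(I+DG)\ =\ (I-G_BD)L. $$
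Summing the second identity over $n$ gives $G-G_B=GDG_B$, and hence $(I+DG)(I-DG_B)=I$. Consequently,
$$ L_B\ =\ (I-G_BD)\,L\,(I-DG_B), $$
which does not depend on the subsequence. For $b\in B$, we have $G_B(x,b)=\Prob_x(S_{T_B}=b)$. By time reversal, $G_B(b,y)$ is the corresponding hitting probability for the dual walk started at $y$. The left factor thus turns $a^*(x)$ and $x$ into $g_B(x)$ and $\lambda_B(x)$. The right factor turns $a^*(-y)$ and $y$ into ${}^{\#}g_B(y)$ and ${}^{\#}\lambda_B(y)$.
\end{proof}

\section{Counterexamples}\label{sec:counter}

\subsection{Theorem \ref{thm:MRW}: positive recurrence of the driving chain is not enough}

\begin{Exa}\label{exa:flower}
We use a version of the infinite petal flower chain of \cite{AB}. Let $\xi_1$ take each of the values $(\pm1,1)$ with probability $1/4$, the value $(0,n_j)$ with probability $p_j:=4^{-j}/n_j$ for $j\ge1$, and the value $(0,1)$ otherwise. Here $2\le n_1<n_2<\ldots$, and the letter $(0,n_j)$ is realized by a deterministic cycle of length $n_j$ through the state $i$. Then (A1) holds and $\mu<\infty$.

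Let $f^{(j)}$ be the return law of the model in which the mass of the petals $j,j+1,\ldots$ is moved to the letter $(0,1)$. It depends only on $n_1,\ldots,n_{j-1}$. Since $f^{(j)}$ is summable, we can choose $n_j$ such that $n_jf^{(j)}_{n_j-1}\le8^{-j}$. An excursion of duration $n_j-1$ uses none of these petals, whence
$$ f_{n_j-1}\ \le\ f^{(j)}_{n_j-1}\ \le\ 2^{-j}p_j\ \le\ 2^{-j}f_{n_j}. $$
So Theorem \ref{thm:MRW}(a) fails.
\end{Exa}

\subsection{Theorem \ref{thm:MRW}: $\Z^d$ cannot be replaced by an arbitrary infinite abelian group}

\begin{Exa}\label{exa:torsion}
Let $\Lambda$ be the increasing union of the groups $\Lambda_j=(\Z/2\Z)^j$. We construct step laws $\nu_j$ which charge every point of $\Lambda_j$, starting with the uniform law on $\Lambda_1$. For the walk with step law $\nu_j$, the Perron--Frobenius theorem gives $f_n\sim c\rho^n$ with $c,\rho>0$, and thus $(f*f)_n/f_n\to\infty$. We can therefore pick $n_j\ge j$ such that
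$$ (f*f)_{n_j}\ >\ jf_{n_j}\quad\text{and}\quad u_0+\ldots+u_{n_j}\ >\ j. $$
These inequalities remain valid for all step laws on $\Lambda$ within some total variation distance $\delta_j\in(0,1)$ of $\nu_j$. Let $\nu_{j+1}$ be the mixture of $\nu_j$ and the uniform law on $\Lambda_{j+1}$ in which the latter has weight $2^{-j-1}\min_{k\le j}\delta_k$. Then $\nu_j$ converges to a law $\nu$ which charges every point of $\Lambda$ and lies within $\delta_j$ of $\nu_j$ for each $j$. The walk with step law $\nu$ is symmetric, irreducible, aperiodic and recurrent, but $\limsup_{n\to\infty}(f*f)_n/f_n=\infty$.
\end{Exa}

\section{Appendix}

\begin{Lemma}\label{lem:LD}
Assume (A1) and (A2). Fix $\eps>0$, $m\ge1$, a nonempty word $\gamma$, $x\in\Z^d$ and finite sets $B\ne\emptyset$ and $K$. For each of the following properties, the words $w$ of duration $n$ which have it are of total weight $O(e^{-cn})$ for some $c>0$:
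\begin{description}\itemsep2pt
\item[(a)] $\big||w|-n/\mu\big|>\eps n$.
\item[(b)] $|O_\gamma(w)-p(\gamma)n/\mu|>\eps n$.
\item[(c)] $N_m(w)>2r_mn$.
\item[(d)] $x+w(j)\notin B$ for $0<j<|w|$, and $x+w(j)\in K$ for more than $\eps n$ of these $j$.
\end{description}
\end{Lemma}

\begin{proof}
We use \eqref{eq:weight} throughout.

(a) If an initial segment of duration $n$ has this property, then $\tau_k\le n$ for $k=\lfloor n/\mu+\eps n\rfloor$, or $\tau_k\ge n$ for $k=\lceil n/\mu-\eps n\rceil$. Both events are exponentially unlikely by (A2) and Chernoff's bound.

(b) The indicators of the events $\{(\xi_{j+1},\ldots,\xi_{j+|\gamma|})=\gamma\}$ have mean $p(\gamma)$. They are iid when $j$ runs through a residue class modulo $|\gamma|$. By Hoeffding's inequality, their averages are exponentially concentrated. Now use (a) with $\eps/2$ to enclose $O_\gamma(w)$ between two sums of these indicators over deterministic ranges.

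(c) Let $Y_j$ indicate that no nonempty loop of duration less than $m$ occurs in $(\xi_k)_{k\ge1}$ at $j$. It has mean $r_m>0$ and depends only on $\xi_{j+1},\ldots,\xi_{j+m}$. An initial segment $w$ of duration $n$ satisfies $N_m(w)\le Y_0+\ldots+Y_{n-1}$. Conclude as in (b).

(d) Started at a point of $K\setminus B$, the embedded walk has positive probability of reaching $B$ before returning to that point. So the number of visits to each such point before reaching $B$ has a geometric tail.
\end{proof}

\begin{Lemma}\label{lem:convolution}
Suppose that parts (a) and (b) of Theorem \ref{thm:MRW} hold. Let $(\alpha_n)_{n\ge1}$ and $(\beta_n)_{n\ge1}$ be nonnegative and $O(f_n)$. Suppose that, along some sequence of integers $n\to\infty$, we have $\alpha_{n-k}/f_n\to\alpha$ and $\beta_{n-k}/f_n\to\beta$ for each fixed $k$. Then, along this sequence,
$$ \frac1{f_n}\sum_{k=1}^{n-1}\alpha_k\beta_{n-k}\ \to\ \alpha\sum_{k\ge1}\beta_k+\beta\sum_{k\ge1}\alpha_k. $$
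\end{Lemma}

\begin{proof}
The terms with $k<m$ or $k>n-m$ contribute $\beta\sum_{k<m}\alpha_k+\alpha\sum_{k<m}\beta_k$ in the limit. For large $m$, the other terms contribute at most a constant times $r_m$. Let $m\to\infty$.
\end{proof}

\section*{Glossary}

\begin{tabular}{p{0.21\textwidth}p{0.72\textwidth}}
$\tau_k,\ \mu$ & $k$th return time of the driving chain to $i$, and $\mu=\Erw\tau_1$\\
$T,\ T_B$ & first return time to the origin, first positive hitting time of $B$\\
$f_n,\ r_m,\ u_n$ & $\Prob(T=n)$, $\Prob(T\ge m)$, probability of being at the origin at time $n$\\
$|w|,\ t(w),\ p(w)$ & length, duration and weight of the word $w$\\
$w(j)$ & position of $w$ after $j$ letters\\
$O_\gamma(w)$ & number of occurrences of $\gamma$ in $w$\\
$N_m(w)$ & number of occurrences in $w$ of excursions of duration at least $m$\\
$\cP_n^B(x,y)$ & words of duration $n$ from $x$ to $y$ which avoid $B$ in between\\
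$q_n^B(x,y)$ & weight of $\cP_n^B(x,y)$\\
$a,\ a^*$ & potential kernel, and $a^*=a+\1_{\{0\}}$\\
$\succeq$ & coefficientwise order of power series
\end{tabular}

\end{document}
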